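\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\tO}{\tilde{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}

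\begin{document}

\title[The limit rotation is not determined by the data]{The limit rotation of a rigid body with a liquid-filled cavity is not determined by the initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Zhukovskiy's Theorem, every Leray--Hopf solution for a free rigid body with a cavity filled by a viscous liquid tends to a permanent rotation about a principal axis. It has been an open question whether the initial data determine this axis. We show that they do not.

For every body with three distinct moments of inertia, every cavity and every viscosity, there is one initial state of finite energy whose weak solutions converge to rotations about each of the three axes. More generally, arbitrarily close to every unstable permanent rotation there is an initial state from which all permanent rotations with the same modulus of angular momentum and smaller energy are attained. No external force and no symmetry is used.
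\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let a rigid body of positive density contain a cavity $\F$, a bounded domain of class $C^{2,1}$, which is completely filled by a liquid of density $1$ and viscosity $\nu>0$. We use a frame attached to the body, with origin at the centre of mass of the whole structure. In this frame the inertia tensor of the whole structure is $I=\diag(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1\le\lambda_2\le\lambda_3$. If there are no external forces, the relative velocity $u$ of the liquid, the angular velocity $\Omega$ of the body and the total angular momentum $A=I\Omega+\int_\F y\times u\dd y$ satisfy
\begin{equation}\label{eq:sys}
\left\{\begin{array}{rcll}
u'+\Omega'\times y-\nu\Delta u+\nabla\pi+2\Omega\times u+(u\cdot\nabla)u&=&0&\text{in }(0,\infty)\times\F,\\
\dv u&=&0&\text{in }(0,\infty)\times\F,\\
u&=&0&\text{on }(0,\infty)\times\partial\F,\\
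A'+\Omega\times A&=&0&\text{in }(0,\infty).
\end{array}\right.
\end{equation}
By a weak solution we always mean a Leray--Hopf solution with the strong energy inequality, see Section \ref{sec:model}. Zhukovskiy \cite{Zh} predicted that $u(t)\to0$ and that $\Omega(t)$ tends to an eigenvector $\Omega_\infty$ of $I$. This is now known for every weak solution \cite{Di,GMZ,DGMZ,Ga}.

The next question is which eigenvector is attained. Disser \cite{Di} suspected that it may have no answer in the class of weak solutions. Galdi, Mazzone and Zunino \cite[Section 1]{GMZ} observed that they could not exclude two solutions with the same data which end up rotating about different axes. Our main result shows that this happens for every structure whose inertia tensor is not a multiple of the identity.

\begin{thm}\label{thm:main}
Let $\Omega_*\neq0$ be an eigenvector of $I$ with eigenvalue $\lambda_*<\lambda_3$, let $A_*=I\Omega_*$ and let $\delta>0$. There are $u_0\in L^2_\sigma(\F)$ with $\|u_0\|_2<\delta$ and a non-empty relatively open subset $\mathcal U$ of $\{A:|A|=|A_*|,\ |A-A_*|<\delta\}$ such that the following holds for every $A_0\in\mathcal U$.
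\begin{enumerate}
\item For every eigenvector $\Omega_\infty$ of $I$ with $|I\Omega_\infty|=|A_0|$ and eigenvalue larger than $\lambda_*$, there is a weak solution with initial data $(u_0,A_0)$ such that $\Omega(t)\to\Omega_\infty$.
\item There is a weak solution with the same data for which $\Omega(t)$ tends to an eigenvector with eigenvalue $\lambda_*$. If $\lambda_*$ is simple, this eigenvector is $\Omega_*$, and every weak solution with these data tends to $\Omega_*$ or to one of the limits in \emph{(1)}.
\end{enumerate}
The field $u_0$ has compact support in $\F$, is smooth outside a finite set $P$, and satisfies $|u_0(y)|\le C/\operatorname{dist}(y,P)$.
\end{thm}

If $\lambda_*=\lambda_1<\lambda_2<\lambda_3$, a single initial state thus has exactly five limits: the original rotation about the axis of smallest moment, both rotations about the middle axis and both rotations about the axis of largest moment. If $\lambda_*=\lambda_1<\lambda_2=\lambda_3$, every axis in the equatorial plane is attained from a single initial state.

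Weak solutions of \eqref{eq:sys} were constructed by Silvestre and Takahashi \cite{ST}. Besides convergence, the papers \cite{Di,GMZ,DGMZ} contain energy criteria which force the axis of largest moment. Galdi \cite{Ga} and Mazzone, Pr\"uss and Simonett \cite{MPS} proved exponential convergence for all mass distributions and determined the spectral properties of the permanent rotations. The unstable ones are exactly those with $\lambda_*<\lambda_3$.

Theorem \ref{thm:main} contains the non-uniqueness of Leray--Hopf solutions. For the Navier--Stokes equations, following the programme of Jia and \v Sver\'ak \cite{JS}, this was proved with an external force by Albritton, Bru\'e and Colombo \cite{ABC1}, also in bounded domains \cite{ABC2}. Without force, it was proved on $\R^3$ by Hou, Wang and Yang \cite{HWY} with computer assistance and by Hou, Qin, Song and Zhang \cite{HQSZ} analytically. We refer to \cite{GYSHA} for a formalization of \cite{HWY} and for a further construction due to Buckmaster, Coiculescu and Li. These results separate solutions for a short time near a singular point. Since viscosity damps all relative motion, this does not yet affect the limit. We have to follow the solutions until the singular flow has died out, and we have to steer their effect on the body in every unstable direction.

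The mechanism of non-uniqueness which we use is that of \cite{HQSZ}. A decaying flow amplifies a small perturbation, the time-integrated quadratic stress of this perturbation seeds a larger copy of the flow, and a shooting argument carries a difference through infinitely many scales. In \cite{HQSZ} the flows are axisymmetric swirls. A general cavity and the rotation of the body destroy this symmetry. We therefore give a self-contained construction which tolerates arbitrary small errors in $L^2$. It uses long thin pieces of the Kolmogorov shear flow. The instability of this flow is due to Meshalkin and Sinai \cite{MS}. Slowly varying flows serve as approximate solutions in \cite{CG}, and lacunary sums of shear flows appear in the work of Coiculescu and Palasek \cite{CP}. The new points are that the stress of the cascade lies in an explicit cone, that this cone is narrow enough to push the body in any prescribed unstable direction, and that a degree argument for many cascades then reaches all limits, including the unstable ones.

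The paper is organized as follows. Section \ref{sec:model} fixes notation and recalls known results. Section \ref{sec:near} treats motions close to a permanent rotation. In Section \ref{sec:shear} we study the linearization at the shear flow, and in Section \ref{sec:back} we localize this flow. Section \ref{sec:step} contains one step of the cascade on $\R^3$, which is transferred to the cavity in Section \ref{sec:cavity}. In Section \ref{sec:effect} we compute the effect on the body. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Model and Notation}\label{sec:model}

After rescaling time and velocities we may assume $\nu=1$. Fields on $\F$ are extended by zero. We write $(\cdot,\cdot)$ and $\|\cdot\|_q$ for the $L^2$ product and the $L^q$ norm, $D(\psi)$ for the symmetric gradient, $\PP$ for the Leray projection on $\R^3$, and $\mathbb S$ for the trace-free symmetric $3\times3$ matrices. Let $\langle x\rangle=1+|x|$, $H=L^2_\sigma(\F)\cap H^1_0(\F)$ and
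\[
m(u)=\int_\F y\times u\dd y,\qquad (u,\phi)_*=(u,\phi)-m(u)\cdot I^{-1}m(\phi).
\]
The norm $\|\cdot\|_*$ is equivalent to $\|\cdot\|_2$, because $I$ exceeds the inertia tensor of the liquid by a positive definite matrix. For $f\in C_c^\infty(\F)$ we have $m(\curl f)=2\int f$. In particular, $m$ maps $C^\infty_{c,\sigma}(\F)$ onto $\R^3$. With $\Omega=I^{-1}(A-m(u))$, system \eqref{eq:sys} reads
\begin{equation}\label{eq:weak}
\tfrac{\mathrm d}{\mathrm dt}(u,\phi)_*+I^{-1}A'\cdot m(\phi)+(\nabla u,\nabla\phi)+(2\Omega\times u+(u\cdot\nabla)u,\phi)=0,\qquad A'=A\times\Omega,
\end{equation}
for all $\phi\in H$. The modulus $|A|$ is conserved, and the energy is
\[
E=\|u\|_*^2+A\cdot I^{-1}A .
\]
A \emph{weak solution} is a solution of \eqref{eq:weak} with $u\in C_w([0,\infty);L^2_\sigma)\cap L^2(0,\infty;H)$ such that
\begin{equation}\label{eq:EI}
E(t)+2\int_{t'}^t\|\nabla u\|_2^2\le E(t')\qquad\text{for $t'=0$, for almost all $t'>0$, and all $t\ge t'$.}
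\end{equation}
We use the following known results.

\begin{thm}[\cite{Di,DGMZ,Ga}]\label{thm:known}
For every weak solution with $A\neq0$ we have $\|u(t)\|_{H^1}\to0$, and $A(t)$ tends to an eigenvector of $I$. For data in $H\times\R^3$ there is a unique strong solution $u\in L^2_tH^2\cap H^1_tL^2$. It exists as long as $\|\nabla u\|_2$ stays bounded, depends continuously on the data, and satisfies \eqref{eq:EI} with equality.
\end{thm}

We also use Leray's approximation \cite{Le}. An \emph{$N$-regularized solution} solves \eqref{eq:weak} with $(u\cdot\nabla)u$ replaced by $(\tilde u\cdot\nabla)u$, where $\tilde u$ is the mollification of $u$ at length $1/N$. As for the Navier--Stokes equations, these solutions exist globally for data in $L^2_\sigma\times\R^3$, depend continuously on time and data in this space, and satisfy \eqref{eq:EI} with equality. If $N\to\infty$ and the data converge strongly, a subsequence converges to a weak solution, with locally uniform convergence of $A$. No constant below depends on $N$.

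Let $\cL$ be the operator in $L^2_\sigma(\F)$ with $(\cL u,\phi)_*=(\nabla u,\nabla\phi)$. It is self-adjoint for $(\cdot,\cdot)_*$. By the regularity theory for the Stokes system its domain is $H\cap H^2(\F)$, so that
\begin{equation}\label{eq:interp}
\|\nabla u\|_3^2\le C\|\nabla u\|_2\|\cL u\|_2 .
\end{equation}
Let $w$ solve $(w',\phi)_*+(\nabla w,\nabla\phi)=(F,\nabla\phi)+(f,\phi)$ with zero initial value. The spectral theorem, \eqref{eq:interp} and duality give
\begin{equation}\label{eq:duh}
\|w\|_{L^2_tL^2}\le C\int(\|F\|_2+\|f\|_{6/5})\dd t,\qquad
\|w(t)\|_2\le C\int^t\frac{\|F(t')\|_{3/2}}{(t-t')^{3/4}}\dd t'\quad\text{if }f=0 .
\end{equation}

\section{Motions close to a permanent rotation}\label{sec:near}

From now on $A_*$ is as in Theorem \ref{thm:main}. We set $E_j=|A_*|^2/\lambda_j$ and $E_*=|A_*|^2/\lambda_*$. We only consider solutions with $|A|=|A_*|$ and $E\le E_*+1$.

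\begin{lem}\label{lem:diss}
For a weak or regularized solution let $d^2=\int_t^{t+1}\|\nabla u\|_2^2$. There is an eigenvector $\bar A$ of $I$ with $|\bar A|=|A_*|$ and $|A-\bar A|\le Cd$ on $[t,t+1]$. For a regularized solution, also $|E-\bar A\cdot I^{-1}\bar A|\le Cd^2$ on $[t,t+1]$.
\end{lem}

\begin{proof}
Use \eqref{eq:weak} with fixed $\phi_i\in C^\infty_{c,\sigma}$ such that $m(\phi_i)=e_i$. The functions $(u,\phi_i)_*+(I^{-1}A)_i$ vary by at most $Cd$. Hence $A$ is within $Cd$ of a constant $\hat A$ in $L^2(t,t+1)$. Testing $A'=A\times I^{-1}A+O(\|u\|_2)$ with a bump function in time gives $|\hat A\times I^{-1}\hat A|\le Cd$. It follows that $\int_t^{t+1}|A'|\le Cd$, and then that $|A\times I^{-1}A|\le Cd$ on $[t,t+1]$. The components of $A\times I^{-1}A$ are $(\lambda_j^{-1}-\lambda_i^{-1})A_iA_j$, which yields $\bar A$.

The last claim holds because $\bar A$ is a critical point of $A\cdot I^{-1}A$ on the sphere, $\|u\|_2\le Cd$ at some time, and $E$ varies by $2d^2$.
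\end{proof}

\begin{lem}\label{lem:trap}
Let $\delta$ be small. Suppose that a regularized solution satisfies $E_j\le E\le E_j+\delta$ on $[t',t'']$, where $t''\ge t'+1$. Then there is an eigenvector $\bar A$ with eigenvalue $\lambda_j$ and $|\bar A|=|A_*|$ such that $|A(t)-\bar A|\le C\sqrt\delta\,e^{-c(t-t')}$ on $[t',t'']$.
\end{lem}

\begin{proof}
On each subinterval of length one we have $d^2\le\delta$, so the eigenvector in Lemma \ref{lem:diss} has eigenvalue $\lambda_j$. Thus $E(t)-E_j\le C(E(t)-E(t+1))$. Hence $E-E_j$ and $d$ decay geometrically, and we sum the oscillations of $A$.
\end{proof}

Close to $A_*$ we use the coordinates $z=(u,a)$, where $a$ is the projection of $A$ onto $A_*^\perp$, with $\|z\|^2=\|u\|_*^2+|a|^2$. Let $A^+$ be the component of $A$ in the span of the $e_i$ with $\lambda_i>\lambda_*$. It is a linear function $z^+$ of $z$. We have $|A'|\le C\|z\|$ and
\begin{equation}\label{eq:cE}
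E-E_*=\cE(z):=\|u\|_*^2+a\cdot(I^{-1}-\lambda_*^{-1})a .
\end{equation}
In particular, $E<E_*$ implies $A^+\ne0$. The linearization $z'=\LL z$ of \eqref{eq:weak} is
\begin{equation}\label{eq:lin}
\begin{aligned}
&(u',\phi)_*+I^{-1}a'\cdot m(\phi)+(\nabla u,\nabla\phi)+2(\Omega_*\times u,\phi)=0,\\
&a'=A_*\times\big((I^{-1}-\lambda_*^{-1})a-I^{-1}m(u)\big).
\end{aligned}
\end{equation}
Taking $\phi=u$ shows that $\cE(z)'=-2\|\nabla u\|_2^2$ also for \eqref{eq:lin}.

The operator $\LL$ is a bounded perturbation of $\diag(-\cL,0)$, so it generates an analytic semigroup and has compact resolvent. Let $X^u$, $X^0$, $X^s$ be its spectral subspaces for positive, zero and negative real part. Let $P^u$, $P^0$ be the corresponding projections and write $\zeta=P^uz$. We give $X^u$ a scalar product, denoted by a dot, such that $\LL\zeta\cdot\zeta\ge c|\zeta|^2$. For $p\in X^u$ define $\psi^p$ by
\[
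p\cdot P^u(u,0)=(u,\psi^p)_* .
\]
The velocity parts of generalized eigenvectors of $\LL$ and $\LL^*$ solve Stokes systems with right-hand sides in $L^6$. They therefore lie in $H\cap C^1(\overline\F)$, and so does $\psi^p$. The dimension count in the next lemma is known \cite{Ga,MPS}.

\begin{lem}\label{lem:spec}
\begin{enumerate}
\item The map $\zeta\mapsto\zeta^+$ is an isomorphism from $X^u$ onto the span of the $e_i$ with $\lambda_i>\lambda_*$. The map $a\mapsto P^u(0,a)$ is onto. The form $\cE$ is negative definite on $X^u$, and $\cE_1(z):=\cE(z-\zeta)+\|P^0z\|^2$ is comparable to $\|z-\zeta\|^2$.
\item If $p\neq0$, then $D(\psi^p)\not\equiv0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A solution of \eqref{eq:lin} with $u\equiv0$ has $a'=0$, since $m$ is onto, and then $Ia=\lambda_*a$. By the energy identity, every periodic solution is of this kind. These states lie in the null space of the bilinear form $\cE$. A solution $z+t\LL z$ with $\LL^2z=0$ therefore has constant $\cE$, so it is stationary. Hence $X^0=\{(0,a):Ia=\lambda_*a\}$.

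Integrating the energy identity to $t=\pm\infty$ shows that $\cE>0$ on $X^s\setminus\{0\}$ and $\cE<0$ on $X^u\setminus\{0\}$. As $\cE$ differs from $\|\cdot\|^2$ by a form of finite rank, it is coercive on $X^s$. The map $\zeta\mapsto\zeta^+$ is injective by \eqref{eq:cE}. The map $a\mapsto P^u(0,a)$ is injective on the above span, because $\cE\ge0$ on $X^0\oplus X^s$. Comparing dimensions proves (1).

(2) By Korn's inequality it suffices to exclude $\psi^p=0$. In that case $p\cdot P^uz=a^p\cdot a$ with $0\ne a^p\in A_*^\perp$. By \eqref{eq:lin}, $p\cdot\LL P^u(u,0)=k\cdot m(u)$ with some $k\ne0$. The left-hand side equals $(u,\psi)_*$ for some $\psi\in H$. So $\psi-\tilde k\times y$ is a gradient, where $\tilde k=k+I^{-1}m(\psi)$. Since $\int\curl\psi=0$, we get $\tilde k=0$, then $\psi=0$, and finally $k=0$. This is a contradiction.
\end{proof}

For strong solutions (with $\tilde u=u$) and for regularized solutions, \eqref{eq:weak} gives
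\begin{equation}\label{eq:zeta}
p\cdot(\zeta'-\LL\zeta)=\int_\F u\cdot(\tilde u\cdot\nabla)\psi^p\dd y+O(\|u\|_1^2+|a|^2),\qquad|p|=1 .
\end{equation}

\begin{lem}\label{lem:exit}
There are $\delta_0,c_0>0$ with the following property. Suppose that at some time a regularized solution has $A\cdot A_*>0$, $0<|\zeta|<\delta_0$ and $\|z\|^2\le c_0|\zeta|$. Then $|\zeta|'\ge c|\zeta|$ until $|\zeta|$ reaches $\delta_0$. At that moment $E\le E_*-c\delta_0^2$ and $A^+\cdot\zeta^+>0$.
\end{lem}

\begin{proof}
Expand $\cE(z-\zeta)=\cE(z)-2\cE(z,\zeta)+\cE(\zeta)$. The first term satisfies the same identity as for the linear system. In the other two terms, and in $\|P^0z\|^2$, the nonlinearity is only tested with functions from a fixed finite-dimensional subspace of $C^1(\overline\F)$. The linear contributions add up to $-2$ times the Dirichlet integral of the velocity part of $z-\zeta$. Hence
\[
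\cE_1'\le C\|z\|^3,\qquad|\zeta|'\ge2c|\zeta|-C\|z\|^2,\qquad\|z\|^2\le C(\cE_1+|\zeta|^2).
\]
Suppose that $\cE_1\le\delta_0^{3/2}|\zeta|$ and $|\zeta|\le\delta_0$. For small $\delta_0$ we get $|\zeta|'\ge c|\zeta|$ and $\cE_1'\le C\delta_0^2|\zeta|<\delta_0^{3/2}|\zeta|'$. So the first inequality persists, and it holds initially if $c_0$ is small. When $|\zeta|=\delta_0$ we have $\|z-\zeta\|\le C\delta_0^{5/4}$, and Lemma \ref{lem:spec} gives the last two claims.
\end{proof}

\section{Amplification by a decaying shear flow}\label{sec:shear}

In Sections \ref{sec:shear} to \ref{sec:step} we work on $\R^3$. Let $M$ be large and put
\[
\tau(t)=M(1-e^{-t}),\qquad V=\tau'(t)\cos x_2\,e_1,\qquad\cK_bw=-\PP\dv(b\otimes w+w\otimes b).
\]
The Navier--Stokes equations linearized at $V$ are $w'=\Delta w+\cK_Vw$. For solenoidal $w$ the pressure satisfies $\Delta\pi=-2\partial_2V_1\,\partial_1w_2$, and
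\[
(\partial_t-\Delta)\Delta w_2=-V_1\partial_1(\Delta w_2+w_2).
\]
The equations decouple into \emph{classes} $\omega=(\alpha,\beta,\gamma)$, $|\beta|\le\frac12$, where the class $\omega$ consists of the frequencies $(\alpha,\beta+n,\gamma)$, $n\in\mathbb Z$. Let $\kappa^2=\alpha^2+\gamma^2$, $q_n=\kappa^2+(\beta+n)^2$ and $v_n=\hat w_2(\alpha,\beta+n,\gamma)$. In $\ell^2$, with norm $|\cdot|$, we obtain
\begin{equation}\label{eq:chain}
v_n'=-q_nv_n+\tau'(\cA_\omega v)_n,
\end{equation}
\[
(\cA_\omega v)_n=-\frac{i\alpha}{2q_n}\sum_\pm(q_{n\pm1}-1)v_{n\pm1}=-\frac{i\alpha}2(v_{n+1}+v_{n-1})-\frac{i\alpha(\beta+n)}{q_n}(v_{n+1}-v_{n-1}).
\]
Thus $\cA_\omega$ is the sum of a bounded skew-adjoint operator and a compact one. It is norm-continuous in $\omega\neq0$. Its limit points as $\omega\to0$ are multiples of the nilpotent operator $v\mapsto(v_1-v_{-1})\delta_{n0}$. In particular, the closure $\mathfrak A$ of $\{\cA_\omega:\kappa\le2\}$ is compact. Let $\mu(\omega)\ge0$ be the largest real part of the spectrum of $\cA_\omega$, and let $\mu(0)=0$.

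\begin{lem}\label{lem:mu}
The function $\mu$ is continuous, and it vanishes if $\alpha=0$ or $\kappa\ge1$. Its maximum $\mu_*$ is larger than $\frac14$. The compact set $Z$ of its maximizers lies in $\{\gamma=0,\ \alpha^2>\frac16\}$.
\end{lem}

\begin{proof}
Off the imaginary axis the spectrum consists of isolated eigenvalues of finite multiplicity. This gives continuity. Let $\cA_\omega v=\Lambda v$ with $\re\Lambda>0$. Then $\phi(y)=\sum v_ne^{i(\beta+n)y}$ satisfies
\begin{equation}\label{eq:ray}
\sum_n(q_n-1)v_ne^{i(\beta+n)y}=-\phi_{yy}+(\kappa^2-1)\phi=-\frac{\Lambda\phi}{\Lambda+i\alpha\cos y}.
\end{equation}
So $\phi$ is smooth and $v$ decays rapidly. Put $c_n=1-1/q_n$ and $k_n=\frac{|\alpha|}2|c_nc_{n+1}|^{1/2}$. The sequence $\tilde v_n=|q_n(q_n-1)|^{1/2}v_n$ is not zero and solves
\begin{equation}\label{eq:sym}
\Lambda\tilde v_n=-\frac{i\alpha}2\sum_\pm\operatorname{sgn}(c_{n\pm1})|c_nc_{n\pm1}|^{1/2}\tilde v_{n\pm1}.
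\end{equation}
The Hermitian part of this matrix has entries only where $c_nc_{n+1}<0$, and their modulus is $k_n$. Its norm bounds $\re\Lambda$. At most two of the $c_n$ are negative, and none is if $\kappa\ge1$.

If only $c_0$ is negative, then $c_1+c_{-1}\le2q_0/(1+q_0)$ by convexity, and
\[
(\re\Lambda)^2\le k_0^2+k_{-1}^2\le\frac{\alpha^2(1-q_0)}{2(1+q_0)}\le\frac{\alpha^2(1-\alpha^2)}{2(1+\alpha^2)}.
\]
This is at most $\frac1{16}$ if $\alpha^2\le\frac16$.

If two of the $c_n$ are negative, they are adjacent, and $\re\Lambda\le k_n$ for some $n$ with $c_nc_{n+1}<0$. Let $X=q_nq_{n+1}$ and $Y=-(q_n-1)(q_{n+1}-1)>0$. Then $4\kappa^2=4X-(X+Y)^2\le4X(1-Y)$, so
\[
k_n^2=\frac{\alpha^2Y}{4X}\le\frac{Y(1-Y)}4\le\frac1{16}.
\]
Hence $\mu\le\frac14$ whenever $\alpha^2\le\frac16$.

Now take $\omega=(3^{-1/2},0,0)$, for which $2k_0^2=\frac1{12}$ and $k_1^2=\frac5{312}$. Let $\mathsf J$ be the symmetric tridiagonal matrix on $\ell^2(\{n\ge1\})$ with zero diagonal and off-diagonal entries $k_1,k_2,\dots$. For $\Lambda>0$, \eqref{eq:sym} has an even solution if $\Lambda=2k_0^2\,((\Lambda+i\mathsf J)^{-1})_{11}$. Since $(\mathsf J^k)_{11}=0$ for odd $k$, this condition is
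\[
1=\tfrac1{12}((\Lambda^2+\mathsf J^2)^{-1})_{11}.
\]
The right-hand side tends to $0$ as $\Lambda\to\infty$. By Jensen's inequality it is at least $\frac1{12}(\Lambda^2+k_1^2)^{-1}$. So there is a root with $\Lambda^2\ge\frac1{12}-\frac5{312}=\frac7{104}>\frac1{16}$.

Finally, $\cA_\omega=\frac\alpha\kappa\cA_{(\kappa,\beta,0)}$, which is Squire's transformation \cite{Sq}, and $\mu$ is even in $\alpha$. Hence $\gamma=0$ on $Z$.
\end{proof}

\begin{lem}\label{lem:lyap}
Let $\sigma>0$ and suppose that $\cA\in\mathfrak A$ has no spectrum on $\re\Lambda=\sigma$. There are a bounded Hermitian form $\Phi$ and $c,m_0>0$ such that, for all $\cA_\omega$ near $\cA$ and all $M$, the solutions of \eqref{eq:chain} satisfy
\begin{equation}\label{eq:lyap}
\big(e^{-2\sigma\tau}\Phi(v)\big)'\le-c\,\tau'e^{-2\sigma\tau}|v|^2\qquad\text{as long as }\tau'\ge m_0 .
\end{equation}
The same holds for $v=e^{\tau\cA_\omega}v(0)$. If the spectrum of $\cA$ lies to the left of $\sigma$, then $\Phi$ is coercive.
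\end{lem}

\begin{proof}
Let $\Pi_\pm$ be the spectral projections of $\cA-\sigma$ for the right and left half planes; $\Pi_+$ has finite rank. Put
\[
\Phi(v)=2\sigma\int_0^\infty\big(|e^{t(\cA-\sigma)}\Pi_-v|^2-|e^{-t(\cA-\sigma)}\Pi_+v|^2\big)\dd t .
\]
Its derivative along the flow of $\cA-\sigma$ is $-2\sigma(|\Pi_-v|^2+|\Pi_+v|^2)\le-\sigma|v|^2$. It is coercive if $\Pi_+=0$. Since $e^{t\cA}$ is unitary modulo compact operators, $\Phi(v)-|v|^2$ is a compact form. We approximate this compact form in norm by one which involves only finitely many $v_n$. The derivative is then still at most $-\frac\sigma2|v|^2$, also for nearby $\cA_\omega$. The terms $-q_nv_n$ in \eqref{eq:chain} now contribute at most $C|v|^2$, which is absorbed if $\tau'\ge m_0$.
\end{proof}

We now fix all parameters in terms of $M$:
\begin{equation}\label{eq:par}
\begin{gathered}
g(t)=e^{\mu_*\tau(t)},\quad G=e^{\mu_*M},\quad\eps=G^{-4/197},\quad\rho=\eps^3,\quad\eta=\eps^{40},\quad s=\eta/G,\\
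t_0=M^{-3},\quad T=M^2,\quad t_\sharp=\eps^{-1/2},\quad t_1=\rho^{-2}t_0,\quad L=\rho^{-1000}.
\end{gathered}
\end{equation}
A perturbation of size $s$ will be amplified to size $\eta$, and $\rho$ will be the ratio of consecutive scales. The exponents are chosen such that
\begin{equation}\label{eq:gain}
\rho^3\eta^2=\eps^{-1/4}s .
\end{equation}
We write $X\lap Y$, or $X=\tO(Y)$, if $|X|\le C_\delta e^{\delta M}Y$ for every $\delta>0$ and all large $M$. This notation absorbs powers of $M$, but no power of $\eps$. On subintervals $[t_0,t']$ of $[t_0,T]$ we use the norm
\[
\|w\|_g=\|w/g\|_{L^\infty_tL^2}+\|w/g\|_{L^2_tH^1}.
\]

\begin{prop}\label{prop:upper}
Let $0\le\vartheta\le1$. If $w$ is a solenoidal solution of $w'=\Delta w+\cK_{\vartheta V}w$ whose classes lie in a closed set $Z'$, then
\begin{equation}\label{eq:upper}
\|w(t)\|_2\lap e^{(\tau(t)-\tau(t'))\max_{Z'}\mu}\|w(t')\|_2\qquad(t\ge t').
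\end{equation}
Every solution of $w'=\Delta w+\cK_{\vartheta V}w+f$, solenoidal or not, satisfies
\begin{equation}\label{eq:gest}
\|w\|_g\lap\|w(t_0)\|_2+\|f/g\|_{L^2_tH^{-1}} .
\end{equation}
\end{prop}

\begin{proof}
We first bound $w_2$. For $\kappa\le2$ we use Lemma \ref{lem:lyap} with $\sigma=\max_{Z'}\mu+\delta$, a finite covering, and $\vartheta M$ in place of $M$. Once $\tau'\le m_0$, the remaining growth is at most $e^{Cm_0}$. For $\kappa\ge2$ the quantity $\sum q_n(q_n-1)|v_n|^2$ does not increase. It suffices to combine this with the parabolic estimate $\|w(t'+M^{-2})\|_{H^2}\le CM^2\|w(t')\|_2$. The other components are bounded by means of the energy inequality $\|w\|_2'\le\tau'\|w_2\|_2$. This proves \eqref{eq:upper}.

Next let $\tilde w$ solve the heat equation with data $w(t_0)$ and force $f$. It satisfies \eqref{eq:gest} by the energy estimate, because $g$ increases. The difference $w-\tilde w$ is solenoidal and is forced by $\cK_{\vartheta V}\tilde w$, whose $L^2$ norm is at most $CM\|\tilde w\|_{H^1}$. Now use Duhamel's formula with \eqref{eq:upper}, and then the energy estimate for the gradient.
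\end{proof}

For $S\in\mathbb S$ let $W_S$ solve $W_S'=\Delta W_S+\cK_VW_S$ with $W_S(0)=-s\,\PP\dv(S\delta_{x=0})$. The kernel of $e^{t\Delta}\PP\dv$ is bounded by $CK_t$, where $K_t=(\sqrt t+|x|)^{-4}$, and $\int_0^tK_{t-t'}*K_{t'}\dd t'\le C\sqrt t\,K_t$. Since $M\sqrt{t_0}\to0$, the Duhamel series for $W_S$ converges on $(0,t_0]$ and its first term dominates. Thus
\begin{equation}\label{eq:W0}
|W_S(t,x)|\le Cs|S|K_t(x)\quad(t\le t_0),\qquad\|W_S(t_0)\|_2\ge c\,t_0^{-5/4}s|S| .
\end{equation}
Moreover,
\begin{equation}\label{eq:W1}
\|W_S\|_g+\|xW_S\|_g\lap s|S|,\qquad\|W_S(T)\|_2\lap\eps\eta|S| .
\end{equation}
Indeed, the symbol of $\PP\dv$ is Lipschitz. So $x_jW_S$ solves the same equation with a force bounded in $L^2$ by $CM\|W_S\|_{H^1}$, and \eqref{eq:gest} applies. For the second bound choose $\alpha_0>0$ such that $\mu\le\mu_*/2$ for $|\alpha|\le\alpha_0$. These classes contribute $\tO(G^{1/2}s|S|)$. The other classes gain a factor $e^{M-\alpha_0^2T/2}$ by the energy inequality.

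The \emph{stress} $\cO(w)\in\mathbb S$ of a field $w$ is defined by
\begin{equation}\label{eq:O}
B:\cO(w)=\int_{t_0}^T\!\!\int_{\R^3}\Big(w\cdot Bw+\partial_2V_1\,w_2\,(B_{11}w_1+B_{13}w_3)\Big)\dd x\dd t\qquad(B\in\mathbb S).
\end{equation}
The second term accounts for the change which $w$ causes in the shear flow. By \eqref{eq:W1}, $|\cO(W_S)|\lap\eta^2|S|^2$. Let
\[
\cC=\{S\in\mathbb S:\min(-S_{11},S_{22})\ge M^{-2}|S|\}.
\]

\begin{prop}\label{prop:cone}
Let $S\in\cC$ and $\cO=\cO(W_S)$. Then $\eta^2|S|^2\lap|\cO|$ and $\min(-\cO_{11},\cO_{22})\ge2M^{-2}|\cO|$.
\end{prop}

\begin{proof}
Write $w=W_S$ and $\mathcal I=\int_{t_0}^T\|w\|_2^2$. Given $m_0$ from Lemma \ref{lem:lyap}, define $t_*$ by $\tau'(t_*)=m_0$.

\emph{Step 1: $\eta^2|S|^2\lap\mathcal I$.} The equation commutes with the reflections in $x_2$ and in $x_3$. Averaging over them replaces $S$ by its diagonal part, whose norm is at least $M^{-2}|S|$, and does not increase $\mathcal I$. So let $S$ be diagonal. Up to a constant factor,
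\[
v(0)=s\big((S_{22}-S_{11})\alpha^2+(S_{22}-S_{33})\gamma^2\big)v^\omega,\qquad v_n^\omega=(\beta+n)/q_n .
\]
Given a small $\delta>0$, choose $\omega=(\alpha,\beta,0)$ with $2\beta\notin\mathbb Z$ and an eigenpair $(\Lambda,v)$ of $\cA_\omega$ with $\re\Lambda>\mu_*-\delta$. The sequence $q_n(q_n-1)v_n$ is an eigenvector of the transposed matrix. Its pairing with $v^\omega$ is $\sum(q_n-1)(\beta+n)v_n$, which by \eqref{eq:ray} is a non-zero multiple of $\phi_y(0)$. If $\phi_y(0)$ vanished, $\phi$ would be even by \eqref{eq:ray}. This is impossible, since $\phi(y+2\pi)=e^{2\pi i\beta}\phi(y)$ and $2\beta\notin\mathbb Z$. Hence $|e^{\tau\cA_\omega}v^\omega|\ge ce^{\tau\re\Lambda}$.

Apply Lemma \ref{lem:lyap} with some $\sigma\in(\mu_*-\delta,\re\Lambda)$. Then $\Phi(e^{\tau_0\cA_\omega}v^\omega)<0$ for some $\tau_0$, because otherwise $e^{-\sigma\tau}e^{\tau\cA_\omega}v^\omega$ would be square integrable. In the variable $\tau$, the viscous term in \eqref{eq:chain} is $-q_nv_n/(M-\tau)$. So on $[0,\tau_0]$ the viscous solution converges to the inviscid one as $M\to\infty$, uniformly for classes $\tilde\omega$ near $\omega$ and data $v^{\tilde\omega}$. By \eqref{eq:lyap}, these solutions have norm at least $ce^{\sigma M}$ on $[t_*-1,t_*]$. Integrating over $\tilde\omega$ gives $\mathcal I\ge c_\delta e^{2\sigma M}s^2|S|^2$, as claimed.

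We call a quantity negligible if it is $\tO(G^{-c}\mathcal I)$ for some fixed $c>0$. By \eqref{eq:upper} and Step 1, the classes outside any fixed neighbourhood of $Z$ make negligible contributions to $\mathcal I$ and $\cO$. By \eqref{eq:W1}, $\|w(t_0)\|_2^2$ and $\|w(T)\|_2^2$ are negligible.

\emph{Step 2: $w_3$ is small.} Cover $Z$ by finitely many neighbourhoods from Lemma \ref{lem:lyap}, each with some $\sigma\in(\frac18,\frac14)$. In these classes, integrate \eqref{eq:lyap} over $[t_0,t_*]$ and use the Cauchy--Schwarz inequality. Since the growth after $t_*-1$ is bounded by a constant, we find
\[
\int_{t_0}^T\tau'|v|\dd t\le C\big(e^{M/4}|v(t_0)|+|v(t_*)|\big)\le C\big(e^{M/4}|v(t_0)|+\|v\|_{L^2(t_0,T)}\big).
\]
The equation $w_3'+V_1\partial_1w_3-\Delta w_3=-\partial_3\pi$ gives $|\hat w_3|'\le-\alpha^2|\hat w_3|+C|\gamma|\tau'|v|$ in each of these classes. Restrict $w$ to a smaller neighbourhood of $Z$, on which $|\gamma|\le\gamma_0$. As $\mu_*>\frac14$, we obtain $\int\|w_3\|_2^2\le C\gamma_0^2\mathcal I$ up to a negligible term.

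\emph{Step 3: the signs.} By the energy identity, $\iint\partial_2V_1w_1w_2=-\int\|\nabla w\|_2^2$ up to negligible terms. At a frequency $\xi$ with $q=|\xi|^2$, incompressibility gives $|\hat w_1|^2\le(1-\alpha^2/q)|\hat w|^2$. Therefore, up to negligible terms and with the unitary Fourier transform,
\begin{align*}
-3\cO_{11}&=\iint(2|\nabla w|^2+|w|^2-3w_1^2)\ge\iint\Big(2q-2+\frac{3\alpha^2}q\Big)|\hat w|^2,\\
3\cO_{22}&=\iint(|\nabla w|^2+2|w|^2-3w_1^2-3w_3^2)\ge\iint\Big(q-1+\frac{3\alpha^2}q\Big)|\hat w|^2-C\gamma_0^2\mathcal I .
\end{align*}
The two brackets are at least $2\sqrt6|\alpha|-2$ and $2\sqrt3|\alpha|-1$. Both are bounded below by a positive constant near $Z$, by Lemma \ref{lem:mu}. For small fixed $\gamma_0$ we get $\min(-\cO_{11},\cO_{22})\ge c\mathcal I$. Since $|\cO|\le CM\mathcal I$, the proof is complete.
\end{proof}

\section{The background flow and its test functions}\label{sec:back}

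Let $\chi$ be smooth with $0\le\chi\le1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. With $x_\perp=(x_2,x_3)$, the function
\[
\Theta(t,x)=\frac1{1+\rho^2t}\exp\Big(-\frac{t+\rho^2|x_\perp|^2/4}{1+\rho^2t}\Big)\sin\frac{x_2}{1+\rho^2t}
\]
solves the heat equation. We define
\begin{gather*}
\varphi=M\chi(t/T)\chi(|x|/L)\Theta,\qquad b^0=\curl(\varphi e_3)=(\partial_2\varphi,-\partial_1\varphi,0),\\
b^n(t,x)=\rho^{-n}b^0(\rho^{-2n}t,\rho^{-n}x),\qquad b=\sum_{n\ge-n_1}b^n,\qquad b^{\le k}=\sum_{-n_1\le n\le k}b^n .
\end{gather*}
Here $n_1\in\{0,1,\dots,\infty\}$ is the number of coarser levels, and all estimates are uniform in $n_1$. For $t\ge t_0$ we have $b=b^{\le0}$, and for $t\ge T$ we have $b=b^{\le-1}$. Let $\vartheta(x)=\chi(|x|/L)e^{-\rho^2|x_\perp|^2/4}$. On $[0,T]$, the explicit formula gives
\begin{equation}\label{eq:bV}
|\nabla\vartheta|+|b^{\le0}-\vartheta V|\lap\rho,\qquad|b^{\le0}-V|+|\partial_2b^0_1-\partial_2V_1|\lap\rho\langle x\rangle .
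\end{equation}

Without the cut-offs, $b$ would be a parallel flow solving the heat equation, and hence an exact Navier--Stokes solution. Write the residual as
\[
R=b'-\Delta b+(b\cdot\nabla)b=\sum_nR^n,
\]
where $R^n$ collects the terms whose finest factor is $b^n$. Every term of $R^0$ contains a derivative of a cut-off. Hence $|R^0|\le CM^2L^{-1}e^{-\rho^2|x_\perp|^2/8}$, and $R^0$ is supported in $\{t\le T,\ |x|\le L\}$. After rescaling, the same is true of each $R^n$. It follows that
\begin{equation}\label{eq:R}
\|R(t)\|_2\le\rho^{150}\quad(t\ge t_0),\qquad\int_0^\infty(\|R\|_2+\|R\|_{6/5})\dd t\le\rho^{150}\quad(n_1=0).
\end{equation}

\begin{lem}\label{lem:gest}
Estimate \eqref{eq:gest} holds for solutions of $w'=\Delta w+\cK_bw+f$.
\end{lem}

\begin{proof}
Let $\chi_{x_0}(x)=c\rho^{3/4}\chi(\rho^{1/2}|x-x_0|)$, normalized in $L^2$. The field $\chi_{x_0}w$ solves the equation of Proposition \ref{prop:upper} with the constant $\vartheta(x_0)$ and the force
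\[
\chi_{x_0}f+[\chi_{x_0},\Delta]w+[\chi_{x_0},\cK_b]w+\cK_{b-\vartheta(x_0)V}(\chi_{x_0}w).
\]
In $L^2(\mathrm dx_0;H^{-1})$ the first term is at most $C\|f\|_{H^{-1}}$, and the others are $\tO(\rho^{1/2}\|w\|_{H^1})$. For the last term this follows from \eqref{eq:bV}. For the third it follows from Plancherel's theorem in $x_0$, since the symbol of $\PP\dv$ is Lipschitz. We square \eqref{eq:gest}, integrate in $x_0$ and absorb these terms.
\end{proof}

A field $w$ which solves $w'=\Delta w+\cK_bw$ has constant pairing with every solenoidal solution of the adjoint equation $\Psi'+\Delta\Psi+2\PP(D(\Psi)b)=0$. We show next that adjoint solutions which vary slowly in $x_1$ are not amplified by the instability.

Let $\|f\|_W$ be the total variation of the Fourier transform of $f$, normalized such that $\|1\|_W=1$. This is an algebra norm which dominates $\|f\|_\infty$. Both $\PP$ and $e^{t\Delta}$ are bounded in it, and $\|\nabla e^{t\Delta}f\|_W\le Ct^{-1/2}\|f\|_W$. For $\bullet\in\{2,W\}$ put
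\[
[f]_\bullet(t)=\sup_{t\le t'\le T}\int_{t'}^T(t''-t')^{-1/2}\|f(t'')\|_\bullet\dd t'' .
\]

\begin{lem}\label{lem:test}
Let $\tilde b=b^{\le0}$ or $\tilde b=b^{\le500}$. Let $f\in C([0,T];H^\infty)$ satisfy $\|\partial_1^jf\|_2\lap\eps^{j/4}L$ for each $j\ge0$. There is a solenoidal $\Xi\in C^1([0,T];H^\infty)$, depending linearly on $f$, such that $\Xi(T)=0$ and
\[
\int_0^T\big\|\Xi'+\Delta\Xi+\PP(2D(\Xi)\tilde b+f)\big\|_2\dd t\le L^{-1},\qquad\|\Xi(t)\|_\bullet+\|\nabla\Xi(t)\|_\bullet\lap[f]_\bullet(t).
\]
\end{lem}

\begin{proof}
Define
\[
f_0=f,\qquad\Xi_k(t)=\int_t^Te^{(t'-t)\Delta}\PP f_k(t')\dd t',\qquad f_{k+1}=2D(\Xi_k)\tilde b .
\]
Then $\Xi=\sum_{k<2k_0}\Xi_k$ leaves the residual $\PP f_{2k_0}$. By the definition of $b$,
\[
[\partial_1^j\tilde b]_W(0)\lap\eps^{j/4},\qquad[\partial_1^j\tilde b_2]_W(0)\lap\eps^{(j+1)/4}.
\]
Hence $\|\Xi_k\|_\bullet+\|\nabla\Xi_k\|_\bullet\lap[f_k]_\bullet$ and $[f_{k+1}]_\bullet\lap[f_k]_\bullet$. This gives the second claim for any fixed $k_0$.

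For the first claim let $[f]_{(l)}=\sum_{j\le l}\eps^{-j/4}[\partial_1^jf]_2(0)$. The preceding bounds also hold in these norms, and $[\partial_1f]_{(l)}\le\eps^{1/4}[f]_{(l+1)}$. Up to a term with the small factor $\tilde b_2$,
\[
f_{k+1}=\tilde b_1\big(\partial_1\Xi_k+\nabla(\Xi_k\cdot e_1)\big),\qquad f_{k+1}\cdot e_1=2\tilde b_1\partial_1\Xi_k\cdot e_1 .
\]
So $[f_{k+1}\cdot e_1]_{(l)}\lap\eps^{1/4}[f_k]_{(l+1)}$. Because $\nabla(\PP f\cdot e_1)=\nabla(f\cdot e_1)-\nabla\Delta^{-1}\dv\partial_1f$, both $\nabla(\Xi_{k+1}\cdot e_1)$ and $\partial_1\Xi_{k+1}$ gain the same factor. Therefore $[f_{k+2}]_{(l)}\lap\eps^{1/4}[f_k]_{(l+1)}$, and the residual is $\tO(\eps^{k_0/4}L)$. As $L$ is a fixed power of $1/\eps$, a fixed $k_0$ suffices.
\end{proof}

The following lemma identifies the leading correction to a slowly varying strain $B$.

\begin{lem}\label{lem:corr}
Let $B(t,x)\in\mathbb S$ satisfy $\|B\|_W\lap1$ and $\|B'\|_W+\|\nabla B\|_W+\|\nabla^2B\|_W\lap\rho$ on $[0,T]$. Put
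\[
\Xi^B=\PP(Bb^0),\qquad f^B=(\partial_t+\Delta)\Xi^B+2\PP\big(Bb^0+D(\Xi^B)b^{\le0}\big).
\]
Then $\|\partial_j\Xi^B-\delta_{j2}\,\partial_2b^0_1\,(B_{11},0,B_{13})\|_W\lap\rho$ and $\|f^B\|_W\lap\rho$.
\end{lem}

\begin{proof}
Let $\equiv$ denote equality up to $\tO(\rho)$ in $\|\cdot\|_W$. We have $b^0=\sum_\pm e^{\pm ix_2}b_\pm$, where $\nabla b_\pm\equiv0$ and $b_\pm\equiv(b_\pm\cdot e_1)e_1$. The symbol of $\partial_j\PP$ is Lipschitz and equals $\pm i\delta_{j2}(\mathrm{Id}-e_2\otimes e_2)$ at $\pm e_2$. This proves the first claim.

Next, $(\partial_t+\Delta)b^0\equiv-2b^0$, so $(\partial_t+\Delta)\Xi^B+2\PP(Bb^0)\equiv0$. By the first claim,
\[
2\PP(D(\Xi^B)b^{\le0})\equiv\PP(B_{11}b_1^0\nabla b_1^0)=-\tfrac12\PP((b_1^0)^2\nabla B_{11})\equiv0.\qedhere
\]
\end{proof}

\section{Passage from one scale to the next}\label{sec:step}

The field $b+w$ solves the Navier--Stokes equations on $\R^3$ if $\dv w=0$ and
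\begin{equation}\label{eq:w}
w'=\Delta w+\cK_bw-\PP\dv(w\otimes w)-\PP R .
\end{equation}

\begin{prop}\label{prop:step}
Let $w$ be a strong solution of \eqref{eq:w} on $[t_0,t']$, $t'\le t_1$, with $\|w\|_{H^1}\le\eta/\eps$. Suppose that $\|w(t_0)-W_S(t_0)\|_2\le\eps s$ for some $S\in\cC$ with $|S|\le2$.
\begin{enumerate}
\item We have $\|w(t)\|_2\lap\eta$, and $\|w(t)-W_S(t)\|_2\lap\eps\eta$ for $t\le T$.
\item Let $t'=t_1$, $n_1\ge1$ and $w^+(x)=\rho^{-1}w(t_1,x/\rho)$. Then there is $S^+\in\cC$ with $\|w^+-W_{S^+}(t_0)\|_2\lap\eps^{5/4}s$ and
\begin{equation}\label{eq:Splus}
|S^+|\lap\eps^{-1/4}|S|^2,\qquad\eps^{-1/4}\lap|S^+|\quad\text{if }|S|\ge\tfrac14 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) The difference $w-W_S$ solves the equation of Lemma \ref{lem:gest} with the force $\cK_{b-V}W_S-\PP\dv(w\otimes w)-\PP R$. We have $\|w\otimes w\|_2\le C\eps^{-1}\eta\|w\|_{H^1}$. By \eqref{eq:W1}, \eqref{eq:bV} and \eqref{eq:R},
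\[
\|w-W_S\|_g\lap\eps s+\rho s+\eps^{-1}\eta\,(s+\|w-W_S\|_g).
\]
This proves the claim for $t\le T$. On $[T,t_1]$ we have $t_1\|\nabla b\|_\infty\le1$, so the energy estimate gives
\begin{equation}\label{eq:late}
\|w(t)\|_2\le C\|w(\tilde t)\|_2+C\rho^{148}\qquad(T\le\tilde t\le t).
\end{equation}
In particular, $\|w(t)\|_2\lap\eps\eta$ for $t\ge T$, by \eqref{eq:W1}.

(2) Let $\hat t\in\{t_\sharp,t_1\}$ and let $\phi$ be solenoidal with $\|\phi\|_2=1$. Let $\psi$ solve
\[
\psi'+\Delta\psi+2\PP(D(\psi)b^{\le-1})=0\quad\text{on }[0,\hat t],\qquad\psi(\hat t)=\phi .
\]
After parabolic rescaling of $[0,\hat t]$ to $[0,1]$, the coefficient is bounded with all its derivatives. Hence $\|\nabla^k\psi(t)\|_2\le C_k(\hat t-t)^{-k/2}$ and $\|\nabla^k\psi(t)\|_W\le C_k(\hat t-t)^{-k/2-3/4}$. Below we add a corrector, supported in $t\le T$, to obtain a field $\Psi$ with $\|\Psi\|_2\lap1$ which solves the adjoint equation for $b^{\le0}$ up to an error $L^{-1}$ in $L^1_tL^2$. Testing \eqref{eq:w} with $\Psi$ then gives
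\begin{equation}\label{eq:dual}
(w(\hat t),\phi)=\int_{t_0}^{\hat t}\!\!\int w\cdot D(\Psi)w\dd x\dd t+\tO(s).
\end{equation}

First let $\hat t=t_\sharp$. Take $\Psi=\psi+\Xi$, with $\Xi$ from Lemma \ref{lem:test} for $f=2D(\psi)b^0$. Since $\|w\|_4^2\le C\eta^2/\eps^2$, \eqref{eq:dual} yields $\|w(t_\sharp)\|_2\lap\eps^{-5/2}\eta^2$. By \eqref{eq:late} and interpolation,
\begin{equation}\label{eq:verylate}
\|w(t)\|_4^2\le C\|w\|_2^{1/2}\|\nabla w\|_2^{3/2}\lap\eps^{-3}\eta^{5/2}\qquad(t_\sharp\le t\le t_1).
\end{equation}

Now let $\hat t=t_1$ and $B=D(\psi)$. On $[0,t_1/2]$, the field $\rho^{-5/2}B$ satisfies the bounds in Lemma \ref{lem:corr}. Take $\Psi=\psi+\Xi^B+\Xi$, with $\Xi$ from Lemma \ref{lem:test} for $f=f^B$. We split the integral in \eqref{eq:dual} into three parts.

On $[t_\sharp,t_1]$ it is $\tO(\rho^{-1}\eps^{-3}\eta^{5/2})=\tO(\eps^{14}\eta^2)$ by \eqref{eq:verylate}. On $[T,t_\sharp]$ it is $\tO(\rho^{5/2}t_\sharp\eps^2\eta^2)$. On $[t_0,T]$ we use Lemma \ref{lem:corr} and \eqref{eq:bV}. They show that the integrand differs from that of $B(0,0):\cO(w)$ by
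\[
\tO\big(\rho^{5/2}\min(1,\rho\langle x\rangle)\big)|w|^2 .
\]
By (1) and \eqref{eq:W1}, the integral of this error is $\tO(\rho^{5/2}(\rho+\eps^2)\eta^2)$. Altogether,
\[
(w(t_1),\phi)=\cO(w):\nabla\psi(0,0)+\tO(s+\rho^{5/2}\eps^{3/2}\eta^2).
\]

Put $\tilde S=\rho^3\cO(w)/s$ and $\psi^+(t,x)=\rho^{-3/2}\psi(t/\rho^2,x/\rho)$. Then $\psi^+(t_0)$ is an arbitrary solenoidal unit vector. By \eqref{eq:gain} we have $|\tilde S|\lap\eps^{-1/4}$ and
\[
(w^+,\psi^+(t_0))=\rho^{1/2}(w(t_1),\phi)=s\tilde S:\nabla\psi^+(0,0)+\tO(\eps^{5/4}s).
\]
The field $\psi^+$ solves the adjoint equation for $b^{\le0}$, with $n_1-1$ in place of $n_1$. Hence
\[
(W_{\tilde S}(t_0),\psi^+(t_0))=s\tilde S:\nabla\psi^+(0,0)+2\int_0^{t_0}\big(W_{\tilde S},D(\psi^+)(V-b^{\le0})\big)\dd t .
\]
We have $\|\langle x\rangle K_t\|_{4/3}\le Ct^{-7/8}$ and $\|\nabla\psi^+(t)\|_4\le C(t_0-t)^{-7/8}$. By \eqref{eq:W0} and \eqref{eq:bV}, the last integral is therefore $\tO(\rho s|\tilde S|)$. We conclude that $\|w^+-W_{\tilde S}(t_0)\|_2\lap\eps^{5/4}s$.

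Finally, (1) gives
\[
\tilde S=\eps^{-1/4}\big(\eta^{-2}\cO(W_S)+\tO(\eps|S|+\eps^2)\big).
\]
If $|S|\ge\eps^{3/4}$, then Proposition \ref{prop:cone} shows that $S^+=\tilde S$ lies in $\cC$ and satisfies \eqref{eq:Splus}. Otherwise $|\tilde S|\lap\eps^{5/4}$, and we take $S^+=0$.
\end{proof}

\section{The cascade inside the cavity}\label{sec:cavity}

Let $y_1,\dots,y_J\in\F$ be distinct points, where $J\le M^4$, and let $Q_j\in\mathrm{SO}(3)$. For $h>0$ and a field $f$ on $\R^3$ put
\[
\iota_j^hf(y)=h^{-1}Q_jf\big(Q_j^T(y-y_j)/h\big).
\]
Take $n_1=0$. For small $r>0$ we define
\begin{equation}\label{eq:u0}
b_r(t)=\sum_j\iota_j^rb(t/r^2),\qquad u_0=b_r(0),\qquad w=u-b_r,\qquad h_n=r\rho^n .
\end{equation}
The $J$ terms of $b_r$ have disjoint compact supports in $\F$. The field $b_r$ is continuous in time with values in $L^2_\sigma$, and $\|b_r\|_2\le C_Mr^{1/2}$. The field $u_0$ has the regularity stated in Theorem \ref{thm:main}. As $\varphi$ is odd in $x_2$, we have $m(b_r)=0$.

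We call a state at time $h_n^2t_0$ \emph{admissible at level $n$} with coefficients $S_1,\dots,S_J\in\cC$ if $u\in H$, $|A|=|A_*|$ and
\[
\Big\|w-\sum_j\iota_j^{h_n}W_{S_j}(t_0)\Big\|_{L^2(\R^3)}\le h_n^{1/2}\eps s,\qquad\|\nabla w\|_2\le h_n^{-1/2}\eta .
\]

\begin{prop}\label{prop:cavity}
Let $M$ be large. Let $r$ be small, depending on $M$ and the $y_j$, but not on $n$. The strong solution which starts from a state admissible at level $n\ge0$, with $|S_j|\le2$, exists until time $h_n^2t_1$. After the rescaling $w\mapsto h_nw(h_n^2t,h_nx)$, which turns the $\iota_j^{h_n}$ into rigid motions $\iota_j$, it satisfies
\begin{equation}\label{eq:cav}
\sup_{[t_0,t_1]}\|w\|_{H^1}\lap\eta,\qquad\Big\|w-\sum_j\iota_jW_{S_j}\Big\|_{L^2(t_0,T;L^2)}+\|w(T)\|_2\lap\eps\eta .
\end{equation}
If $n\ge1$, its final state is admissible at level $n-1$, with coefficients $S_j^+$ satisfying \eqref{eq:Splus}.
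\end{prop}

\begin{proof}
We work in the rescaled variables. This does not change the constants in \eqref{eq:interp} or in the equivalence of $\|\cdot\|_*$ and $\|\cdot\|_2$. Denote the rescaled background and its residual by $b_r$ and $R_r$. Then
\begin{equation}\label{eq:wcav}
(w',\phi)_*+(\nabla w,\nabla\phi)+\big((b_r\cdot\nabla)w+(w\cdot\nabla)b_r+(w\cdot\nabla)w+R_r+f,\phi\big)=0 .
\end{equation}
Here $f$ is the rescaled version of $2\Omega\times u+I^{-1}A'\times y$, so $\|f\|_2\le Ch_n^{3/2}$.

Let $[t_0,t_r]\subset[t_0,t_1]$ be the maximal interval on which the strong solution exists with $\|w\|_{H^1}\le\eta/\eps$. We test with $\cL w$. By \eqref{eq:interp} and $\|\nabla w\|_2^2\le\|w\|_*\|\cL w\|_*$, we have $\|(w\cdot\nabla)w\|_2^2\le C\|w\|_2\|\nabla w\|_2\|\cL w\|_2^2$. This term can be absorbed, and we obtain
\begin{equation}\label{eq:H1}
(\|\nabla w\|_2^2)'+\|\cL w\|_*^2\le C(\|b_r\|_\infty^4+\|\nabla b_r\|_\infty^2)\|w\|_2^2+C\|R_r+f\|_2^2 .
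\end{equation}

Fix $M$ and take any sequence of admissible states with $r\to0$, at arbitrary levels. It suffices to prove the claims along a subsequence, with constants independent of the sequence. We may assume that $n$ converges in $\mathbb N_0\cup\{\infty\}$ and that $t_r$ and the $S_j$ converge. The centres of the $\iota_j$ move infinitely far from each other and from the boundary.

By \eqref{eq:H1}, $w$ is bounded in $L^2_tH^2\cap H^1_tL^2$. So $\iota_j^{-1}w\to w_j$ in $C_tL^2_{\mathrm{loc}}$ along a subsequence. Moreover, $(w,\iota_j\phi)_*-(w,\iota_j\phi)\to0$ for each fixed $\phi\in L^2(\R^3)$, since in the original variables $\phi$ concentrates on a set of vanishing volume. Hence each $w_j$ satisfies the hypotheses of Proposition \ref{prop:step}, with $n_1=\lim n$.

Consider the energy identity
\begin{equation}\label{eq:wen}
\|w(t)\|_*^2+2\int_{t_0}^t\|\nabla w\|_2^2=\|w(t_0)\|_*^2-2\int_{t_0}^t\big((w\cdot\nabla)b_r+R_r+f,w\big).
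\end{equation}
Outside large balls around the centres, $\nabla b_r$ is uniformly small and $R_r$ is small in $L^2$. So the last integral converges to the sum of the corresponding integrals for the $w_j$. By Proposition \ref{prop:step}(1), it follows that $\|w\|_2\lap\eta$ on $[t_0,t_r]$.

Insert $\|\cL w\|_*^2\ge2k\|\nabla w\|_2^2-k^2\|w\|_*^2$ into \eqref{eq:H1}. With $k=1$ we get $\|\nabla w\|_2\lap\eta$, and therefore $t_r=t_1$. On $[t_1/2,t_1]$ we have $\|b_r\|_\infty^2+\|\nabla b_r\|_\infty\lap\rho^2$. There the choice $k=M^2/t_1$ gives $\|\nabla w(t_1)\|_2\lap\rho\eta$.

Now subtract the energy identities of the $w_j$ from \eqref{eq:wen}, and use weak lower semicontinuity of the dissipation. For every $t\in[t_0,t_1]$ we find
\[
\limsup\Big\|w(t)-\sum_j\iota_jw_j(t)\Big\|_*\le\limsup\Big\|w(t_0)-\sum_j\iota_jw_j(t_0)\Big\|_*\lap\eps s .
\]
Together with Proposition \ref{prop:step}(1) and \eqref{eq:W1}, this gives \eqref{eq:cav}.

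Passing to the units of level $n-1$ multiplies $\|w\|_2$ by $\rho^{1/2}$ and $\|\nabla w\|_2$ by $\rho^{-1/2}$. By Proposition \ref{prop:step}(2), the two quantities in the definition of admissibility are then $\tO(\eps^{5/4}s)$ and $\tO(\rho^{1/2}\eta)$. For large $M$ they are smaller than $\eps s$ and $\eta$.
\end{proof}

A \emph{cascade of depth $N$} is a strong solution on $[h_N^2t_0,r^2T]$ which is admissible at all levels $N,\dots,0$ with coefficients of norm at most $2$, continued after $r^2T$ as an $N$-regularized solution. We denote its initial angular momentum by $A_0$ and the projection of $A_0$ onto $A_*^\perp$ by $a_0$.

As $N\to\infty$ with $M$ and $r$ fixed, the initial velocities of cascades tend to $u_0$ in $L^2$. Cascades satisfy the energy equality. By the compactness argument for Leray's approximation, \emph{every sequence of cascades with $N\to\infty$ and fixed $A_0$ has a subsequence which converges to a weak solution with data $(u_0,A_0)$.}

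\section{The effect on the rigid body}\label{sec:effect}

For $p\in X^u$ let $B_j^p=Q_j^TD(\psi^p)(y_j)Q_j\in\mathbb S$.

\begin{prop}\label{prop:effect}
There is $t_f>0$, depending only on the structure and on $A_*$, with the following property. Let $M$ be large, then $r$ small, and then $N$ large. There is $\zeta_0\in X^u$, independent of $r$ and $N$, such that every cascade of depth $N$ with $|A_0-A_*|\le r^2$ satisfies $\|z(t_f)\|^2\lap\eps^{1/4}\eta^2r^3$ and, for $|p|=1$,
\begin{equation}\label{eq:effect}
p\cdot e^{-t_f\LL}\zeta(t_f)=p\cdot\big(P^u(0,a_0)+r^3\zeta_0\big)+r^3\sum_jB_j^p:\cO(W_{S_j})+\tO(\eps^{1/4}\eta^2r^3).
\end{equation}
Here the $S_j$ are the coefficients of the cascade at level $0$.
\end{prop}

\begin{proof}
The symbol $o(\cdot)$ refers to $r\to0$ with $M$ fixed and $N$ sufficiently large. Let $W=\sum_j\iota_j^rW_{S_j}(t/r^2)$ for $r^2t_0\le t\le r^2T$, and $W=0$ at other times. In the original variables, \eqref{eq:cav} gives
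\begin{equation}\label{eq:phys}
\sup_{t\le r^2t_0}\|w\|_2\lap(r\rho)^{1/2}\eta,\qquad\int^{r^2T}\|w-W\|_2^2\dd t\lap\eps^2\eta^2r^3,\qquad\int^{r^2T}\|w\|_4^2\dd t\lap\rho^{-2}\eta^2r^{3/2}.
\end{equation}
Since $|a'|\le C\|z\|$, we have $|a|\le2r^2$ for $t\le r^2T$.

\emph{Step 1: the time after $r^2T$.} Here $u=w$. The inequality $(\|z\|^2)'+2\|\nabla u\|_2^2\le C\|z\|^2$ and \eqref{eq:cav} give, for $t_f\le1$,
\[
\sup_{[r^2T,t_f]}\|z\|^2+\mathcal D\lap\eps^2\eta^2r,\qquad\text{where }\mathcal D=\int_{r^2T}^{t_f}\|\nabla u\|_2^2\dd t .
\]
Let $X^2=\int_{r^2T}^{t_f}\|u\|_2^2\dd t$. Then $|a|\le C(r^2+X)$ up to time $t_f$. The interval $[r^2T,r^2t_\sharp]$ contributes $\tO(\eps^{3/2}\eta^2r^3)$ to $X^2$. On $[r^2t_\sharp,t_f]$ we use Duhamel's formula for $w$, starting at the initial time, together with \eqref{eq:duh}. The contributions to $X$ are as follows.
\begin{itemize}
\item The initial value of $w$ contributes $o(r^{3/2})$.
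\item By \eqref{eq:W1}, $\int\|b_r\otimes W\|_{3/2}\dd t\lap\eta r^2$. By the second estimate in \eqref{eq:duh}, this term contributes $\tO(t_\sharp^{-1/4}\eta r^{3/2})$.
\item The residual, the term $b_r\otimes(w-W)$, and $w\otimes w$ before $r^2T$ contribute $\tO(\eps\eta r^{3/2})$. This follows from \eqref{eq:R}, \eqref{eq:phys} and $\int\|b_r\|_\infty\dd t\lap r$.
\item The convective term after $r^2T$ contributes at most $C\int\|u\|_4^2\dd t\le CX^{1/2}\mathcal D^{3/4}$.
\item The terms $2\Omega\times u$ and $I^{-1}A'\times y$ contribute at most $C\int\|z\|\dd t\le o(r^{3/2})+Ct_f^{1/2}X$.
\end{itemize}
We fix $t_f$ such that $Ct_f^{1/2}\le\frac12$ and obtain $X\lap\eps^{1/8}\eta r^{3/2}$. Since $\|z(t_f)\|\le C\|z(t)\|$ for $t_f/2\le t\le t_f$, it follows that
\begin{equation}\label{eq:tail}
\|z(t_f)\|^2+\int_{r^2T}^{t_f}\|z\|^2\dd t\lap\eps^{1/4}\eta^2r^3 .
\end{equation}

\emph{Step 2: reduction to the convective term.} We integrate \eqref{eq:zeta} with the factor $e^{-t\LL}$. The time after $r^2T$ is covered by \eqref{eq:tail}. Before $r^2T$, the factor can be dropped at a cost $o(r^3)$. There $\|b_r\|_1+\|W\|_{L^1(\F)}=o(r^{1/2})$, so the error term in \eqref{eq:zeta} contributes $\tO(\eps^2\eta^2r^3)$ by \eqref{eq:phys}.

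The initial value of $\zeta$ is $P^u(0,a_0)+o(r^3)$. Indeed, $(u_0,\psi^p)_*=o(r^3)$ after an integration by parts, because $\int\varphi=0$ and $\curl\psi^p$ is continuous. It remains to evaluate
\[
\mathcal J=r^{-3}\int^{r^2T}\!\!\int_\F u\cdot D(\psi^p)u\dd y\dd t .
\]

\emph{Step 3: the convective term.} We use the units of level $0$. For the constant matrix $B=B_j^p$ let $\Xi_j=\Xi^B+\Xi$. Here $\Xi^B$ is taken from Lemma \ref{lem:corr}, and $\Xi$ from Lemma \ref{lem:test} with $\tilde b=b^{\le500}$ and
\[
f=f^B+2\big(B+D(\Xi^B)\big)\sum_{n=1}^{500}b^n .
\]
Then $\|\nabla\Xi_j\|_\infty\lap1$ on $[0,T]$ and $\|\nabla\Xi\|_\infty\lap\rho$ on $[t_0,T]$. The levels $n>500$ satisfy $\int\|b^n\|_2\dd t\lap\rho^{5n/2-1}L^{1/2}$. Hence
\begin{equation}\label{eq:Xij}
\int_0^T\big\|\Xi_j'+\Delta\Xi_j+2\PP\big((B_j^p+D(\Xi_j))b\big)\big\|_2\dd t\le\rho^{150}.
\end{equation}
The field $\Xi_j$ is linear in $p$ and independent of $r$ and $N$. By density we may take it to have compact support, without affecting these properties.

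Test \eqref{eq:wcav} with $\Xi_r=\sum_j\iota_j\Xi_j$, from the initial time to $T$. The boundary terms in time, the force $f$ in \eqref{eq:wcav} and the difference between the two scalar products all contribute $o(1)$. Add the resulting identity to $\mathcal J$, and insert $u=b_r+w$. On the support of the $j$-th part of $b_r$, we may replace $D(\psi^p)$ by its value at $y_j$, at a cost $o(1)$. By \eqref{eq:Xij}, the terms linear in $w$ then cancel up to $\tO(\rho^{150})$. This leaves
\[
\mathcal J=\sum_j\iint(b\cdot B_j^pb-R\cdot\Xi_j)+\iint w\cdot\big(D(\psi^p)(rx)+D(\Xi_r)\big)w+\tO(\rho^{150})+o(1).
\]
The first sum is linear in $p$ and does not depend on the cascade. We call it $p\cdot\zeta_0$. In the second integral we replace $w$ by $W$, at a cost $\tO(\eps\eta^2)$ by \eqref{eq:phys}. Up to $o(1)$, the result is
\[
\sum_j\int_{t_0}^T\!\!\int W_{S_j}\cdot(B_j^p+D(\Xi_j))W_{S_j}=\sum_jB_j^p:\cO(W_{S_j})+\tO(\rho\eta^2),
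\]
where we used Lemma \ref{lem:corr}, \eqref{eq:bV} and \eqref{eq:W1}. This proves \eqref{eq:effect}.
\end{proof}

We can now choose the positions and orientations. By Lemma \ref{lem:spec}(2) and compactness there is $c_1>0$ such that, for every unit vector $p\in X^u$, we have $|D(\psi^p)|>c_1$ on a non-empty open set. Let $p_1,\dots,p_J$ be an $M^{-3}$-net of the unit sphere of $X^u$. As $\dim X^u\le2$, we can take $J\le M^4$. Choose distinct points $y_j$ with $|D(\psi^{p_j})(y_j)|>c_1$. Choose $Q_j$ such that $B_j^{p_j}=\diag(d_1,d_2,d_3)$ with $d_1\le d_3\le d_2$. For $S\in\cC$ we have
\[
B_j^{p_j}:S=(d_3-d_1)(-S_{11})+(d_2-d_3)S_{22}\ge(d_2-d_1)M^{-2}|S| .
\]
Since $d_2-d_1\ge c_1/2$, it follows that
\begin{equation}\label{eq:push}
B_j^p:S\ge cM^{-2}|S|\qquad\text{for all }S\in\cC\text{ and }|p-p_j|\le2M^{-3}.
\end{equation}

\section{A degree argument and proof of the main result}\label{sec:proof}

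We fix $M$ large and then $r$ small. Let $u_0$ be given by \eqref{eq:u0}, and let
\[
\mathcal U=\big\{A_0:|A_0|=|A_*|,\ |A_0-A_*|<r^2,\ |P^u(0,a_0)+r^3\zeta_0|<\eps\eta^2r^3\big\}.
\]
This set is relatively open, and it is non-empty by Lemma \ref{lem:spec}(1). Fix $A_0\in\mathcal U$. Let $\mathbb R^+_*$ denote the span of the $e_i$ with $\lambda_i>\lambda_*$.

\begin{prop}\label{prop:family}
There is a time $T_0$ such that for all large $N$ there are a family $\Sigma$ of cascades of depth $N$ with initial angular momentum $A_0$, and a subfamily $\partial\Sigma$, with the following properties for every $t\ge T_0$.
\begin{enumerate}
\item Every member of $\partial\Sigma$ satisfies $E(t)\le E_*-c\delta_0^2$.
\item For every non-zero $\bar A\in\mathbb R^+_*$ there is a member of $\partial\Sigma$ for which $A^+(t)$ is a positive multiple of $\bar A$.
\item Some member of $\Sigma$ satisfies $A^+(t)=0$.
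\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: prescribing the amplitudes at level $0$.} Let $S_0=\diag(-1,1,0)/\sqrt2\in\cC$. Choose $\tilde W\in C^\infty_{c,\sigma}(\R^3)$ with $\|\tilde W-W_{S_0}(t_0)\|_{H^1}\le\eps^2s$. For $\theta\in[0,\frac32]^J$ we start at time $h_N^2t_0$ with
\[
w=\sum_j\theta_j\iota_j^{h_N}\tilde W,\qquad A=A_0 .
\]
This state is admissible at level $N$ with coefficients $\theta_jS_0$. If the solution reaches level $n$, let $\mathsf a^n_j(\theta)=|S|$, where $S\in\mathbb S$ minimizes $\|w(h_n^2t_0)-\iota_j^{h_n}W_S(t_0)\|_2$. This is a continuous function of $\theta$. By \eqref{eq:W0}, and since the $J$ profiles become orthogonal as $r\to0$, it differs from $|S_j|$ by at most $\eps$ for the admissible states occurring here.

If the state is admissible at level $n\ge1$ with $\max_j\mathsf a_j^n\le1$, Proposition \ref{prop:cavity} shows that it is admissible at level $n-1$, and that
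\begin{equation}\label{eq:faces}
\mathsf a_j^n\le\eps^{1/2}\ \Rightarrow\ \mathsf a_j^{n-1}\le\eps^{1/2},\qquad\mathsf a_j^n\ge\tfrac12\ \Rightarrow\ \mathsf a_j^{n-1}>1 .
\end{equation}
Define the open sets $\cP_{N+1}=(0,\frac32)^J$ and $\cP_n=\{\theta\in\cP_{n+1}:\max_j\mathsf a_j^n(\theta)<1\}$. By induction and \eqref{eq:faces}, at each point of $\partial\cP_n$ some $\mathsf a_j^n$ is at most $\eps^{1/2}$ or equal to $1$.

We claim that $\mathsf a^n$ has Brouwer degree one on $\cP_n$ over every point of the cube $(\eps^{1/2},1)^J$. For $n=N$ this holds because $|\mathsf a_j^N-\theta_j|\le\eps$. By \eqref{eq:faces}, the linear homotopy from $\mathsf a^n$ to $\mathsf a^{n-1}$ avoids the cube on $\partial\cP_n$. Excision then gives the claim for $n-1$. Every $\theta\in\overline{\cP_0}$ defines a cascade, which depends continuously on $\theta$.

\emph{Step 2: the family.} Let $\mathbb B$ be the closed unit ball of $X^u$. Choose a smooth map $\mathsf c:\mathbb B\to[2\eps^{1/2},\frac34]^J$ such that, for $p\in\partial\mathbb B$,
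\[
\mathsf c_j(p)=\tfrac34\quad\text{if }|p-p_j|\le M^{-3},\qquad\mathsf c_j(p)=2\eps^{1/2}\quad\text{if }|p-p_j|\ge2M^{-3}.
\]
Let $\tilde{\mathsf a}$ be a smooth map within $\eps$ of $\mathsf a^0$. By Sard's theorem, after adding a small constant to $\tilde{\mathsf a}$, zero is a regular value of $\tilde{\mathsf a}(\theta)-\mathsf c(p)$ on $\cP_0\times\mathbb B$ and on $\cP_0\times\partial\mathbb B$. Its zero set $\Sigma$ is a compact manifold of dimension $\dim X^u$, whose boundary $\partial\Sigma$ is the part over $\partial\mathbb B$. By Step 1, the projection $p:(\Sigma,\partial\Sigma)\to(\mathbb B,\partial\mathbb B)$ has degree one modulo $2$. We identify the points of $\Sigma$ with their cascades.

\emph{Step 3: the boundary.} Let $(\theta,p)\in\partial\Sigma$ and consider the sum in \eqref{eq:effect}. The terms with $|p-p_j|\ge2M^{-3}$ have $|S_j|\le3\eps^{1/2}$, so they are $\tO(\eps\eta^2)$. The other terms are non-negative, by Proposition \ref{prop:cone} and \eqref{eq:push}. At least one of them has $|S_j|\ge\frac12$. By the definition of $\mathcal U$ we obtain, for large $M$,
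\[
p\cdot e^{-t_f\LL}\zeta(t_f)\ge\eps^{1/8}\eta^2r^3,\qquad\|z(t_f)\|^2\le c_0|\zeta(t_f)| .
\]
So Lemma \ref{lem:exit} applies. The time $t_e$ at which $|\zeta|$ reaches $\delta_0$ is continuous on $\partial\Sigma$ and bounded by some $T_0$ independent of $N$. As $E$ decreases, (1) follows. Moreover, $A^+\neq0$ after $t_e$.

Let $t\ge T_0$. As maps from $\partial\Sigma$ to $X^u\setminus\{0\}$, the functions $p$, $e^{-t_f\LL}\zeta(t_f)$, $\zeta(t_f)$ and $\zeta(t_e)$ are homotopic. As maps to $\mathbb R^+_*\setminus\{0\}$, so are $\zeta^+(t_e)$, $A^+(t_e)$ and $A^+(t)$. Since $\zeta\mapsto\zeta^+$ is an isomorphism, $A^+(t):\Sigma\to\mathbb R^+_*$ has degree one modulo $2$ over the origin. This gives (3). It also gives (2), because the degree vanishes if the image of $\partial\Sigma$ misses a ray from the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\delta$ is small. For small $r$ we have $\|u_0\|_2<\delta$ and $r^2<\delta$, and all solutions considered satisfy $E\le E_*+\delta$. In each case below we select one cascade for every large $N$ and pass to a weak solution with data $(u_0,A_0)$, as at the end of Section \ref{sec:cavity}. Since $u(t)\to0$, it suffices to determine the limit of $A(t)$.

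\emph{The eigenvalue $\lambda_*$.} Choose a cascade with $A^+(N)=0$. Then $E(N)\ge E_*$, and Lemma \ref{lem:trap} applies on $[r^2T,N]$. In the limit, $|A(t)-\bar A|\le C\sqrt\delta e^{-ct}$ for $t\ge r^2T$, where $\bar A$ is an eigenvector with eigenvalue $\lambda_*$. In particular, $\bar A$ is close to $A_*$, and it equals $A_*$ if $\lambda_*$ is simple.

\emph{The next eigenvalue.} Let $\lambda_j$ be the smallest eigenvalue larger than $\lambda_*$. There is a time $T_1$, independent of $N$, such that $E(T_1)\le E_j+\delta$ on $\partial\Sigma$. Indeed, if $T_1$ is large, then $[T_0,T_1]$ contains a unit interval with very small dissipation. On this interval $E$ is close to one of $E_1,E_2,E_3$ by Lemma \ref{lem:diss}, and this value is smaller than $E_*$ by Proposition \ref{prop:family}(1).

Let $A_\infty=I\Omega_\infty$ have eigenvalue $\lambda_j$. Choose a member of $\partial\Sigma$ for which $A^+(N)$ is a positive multiple of $A_\infty$. Then $A(N)$ has no component with eigenvalue larger than $\lambda_j$, so $E(N)\ge E_j$. Lemma \ref{lem:trap} gives eigenvectors $\bar A_N$ with eigenvalue $\lambda_j$ such that $|A(t)-\bar A_N|\le Ce^{-c(t-T_1)}$ on $[T_1,N]$. Taking $t=N$ shows that $\bar A_N\to A_\infty$. Hence the limit solution satisfies $A(t)\to A_\infty$.

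\emph{The remaining case.} Let $\lambda_*=\lambda_1<\lambda_2<\lambda_3$ and $A_\infty=\pm|A_*|e_3$. Choose a member of $\partial\Sigma$ for which $A^+(T_1+1)$ is a positive multiple of $A_\infty$. In particular, $A_2(T_1+1)=0$. If we had $E(T_1+1)>E_2-\delta$, then Lemma \ref{lem:diss} on $[T_1,T_1+1]$ would place $A(T_1+1)$ within $C\sqrt\delta$ of $|A_*|e_2$ or $-|A_*|e_2$. This is false. So $E\le E_2-\delta$ from time $T_1+1$ on, and $A_3$ can no longer vanish. The limit solution therefore satisfies $A\cdot I^{-1}A\le E_2-\delta$ and $\pm A_3\ge0$ for $t\ge T_1+1$. By Theorem \ref{thm:known}, $A(t)\to A_\infty$.

\emph{No other limits.} Let $\lambda_*$ be simple, and consider any weak solution with data $(u_0,A_0)$. Its limit has energy at most $E_*+\delta$, so the eigenvalue of the limit is at least $\lambda_*$. If it equals $\lambda_*$, then $2\int_0^\infty\|\nabla u\|_2^2\le\delta$. By Lemma \ref{lem:diss}, $A(t)$ then stays within $C\sqrt\delta$ of the set of eigenvectors of modulus $|A_*|$. Since $A_*$ is an isolated point of this set, the limit is $A_*$.
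\end{proof}

\begin{rem}
Let $\lambda_2<\lambda_3$. If $E(0)<|A_0|^2/\lambda_2$, then $A_3$ never vanishes, and all weak solutions with the given data have the same limit. This is the energy criterion of \cite{Di,GMZ}. Theorem \ref{thm:main} with $\lambda_*=\lambda_2$ shows that the threshold is sharp: at energies arbitrarily close to it, the data determine neither the axis nor the sense of the final rotation.
\end{rem}

\begin{rem}
The field $u_0$ lies in $L^{3,\infty}(\F)$ and tends to zero in every $L^q(\F)$ with $q<3$ as $r\to0$. We make no claim about smooth data. By weak--strong uniqueness, two limits from smooth data would require the strong solution to blow up.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABC1} D.~Albritton, E.~Bru\'e and M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.}, 196:415--455, 2022.

\bibitem{ABC2} D.~Albritton, E.~Bru\'e and M.~Colombo. Gluing non-unique Navier--Stokes solutions. \emph{Ann. PDE}, 9:17, 2023.

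\bibitem{CG} J.-Y.~Chemin and I.~Gallagher. Large, global solutions to the Navier--Stokes equations, slowly varying in one direction. \emph{Trans. Amer. Math. Soc.}, 362:2859--2873, 2010.

\bibitem{CP} M.~P.~Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. arXiv:2503.14699, 2025.

\bibitem{Di} K.~Disser. Asymptotic behaviour of a rigid body with a cavity filled by a viscous liquid. arXiv:1405.6221, 2014.

\bibitem{DGMZ} K.~Disser, G.~P.~Galdi, G.~Mazzone and P.~Zunino. Inertial motions of a rigid body with a cavity filled with a viscous liquid. \emph{Arch. Ration. Mech. Anal.}, 221:487--526, 2016.

\bibitem{Ga} G.~P.~Galdi. Stability of permanent rotations and long-time behavior of inertial motions of a rigid body with an interior liquid-filled cavity. arXiv:1704.01438, 2017.

\bibitem{GMZ} G.~P.~Galdi, G.~Mazzone and P.~Zunino. Inertial motions of a rigid body with a cavity filled with a viscous liquid. arXiv:1405.6596, 2014.

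\bibitem{GYSHA} R.~J.~George, C.~Yang, P.~Song, T.~Y.~Hou and A.~Anandkumar. Formalizing Leray--Hopf nonuniqueness for the unforced Navier--Stokes equations. arXiv:2612.04720, 2026.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang. A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations. arXiv:2611.06117, 2026.

\bibitem{HWY} T.~Y.~Hou, Y.~Wang and C.~Yang. Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation. arXiv:2509.25116, 2025.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak. Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space? \emph{J. Funct. Anal.}, 268:3734--3766, 2015.

\bibitem{Le} J.~Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.}, 63:193--248, 1934.

\bibitem{MPS} G.~Mazzone, J.~Pr\"uss and G.~Simonett. A maximal regularity approach to the study of motion of a rigid body with a fluid-filled cavity. arXiv:1804.05403, 2018.

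\bibitem{MS} L.~D.~Meshalkin and Ya.~G.~Sinai. Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid. \emph{J. Appl. Math. Mech.}, 25:1700--1705, 1961.

\bibitem{ST} A.~L.~Silvestre and T.~Takahashi. On the motion of a rigid body with a cavity filled with a viscous liquid. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 142:391--423, 2012.

\bibitem{Sq} H.~B.~Squire. On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls. \emph{Proc. Roy. Soc. London Ser. A}, 142:621--628, 1933.

\bibitem{Zh} N.~Y.~Zhukovskiy. On the motion of a rigid body with cavities filled with a homogeneous liquid drop. \emph{Zh. Fiz.-Khim. Obs. Physics}, 17:81--113, 1885.

\end{thebibliography}

\end{document}
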